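\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\eps}{\epsilon}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

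\title{Sparse Random Graphs and Torsion Homology\\ of Higher Rank Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random geometric graph on a sparse Poisson sample of a closed locally symmetric manifold of rank $r\ge 2$. We show that, after a few corrections, it carries the fundamental group even when the balls around the sample cover a vanishing fraction of the manifold. If the injectivity radius is $R$, this gives a generating set of size $O(\vol\cdot(\log R/R)^{\kappa})$, where $\kappa=2\nu+r-1$ and $\nu$ is the number of indivisible positive roots. For split groups $\kappa=\dim G-1$, and the best previous exponent was $(r-1)/2$. As a consequence we prove the degree one case of the Bergeron--Venkatesh conjecture for torsion-free cocompact lattices of higher rank, with arbitrary coefficient modules. We obtain the conjecture in all degrees for $\HH^2\times\HH^2$, and, with strongly acyclic coefficients and growing injectivity radius, for $\SL_3(\R)$ and $\HH^2\times \HH^3$.
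\end{abstract}

\section{Introduction}

\subsubsection*{Motivation}

Let $X$ be a symmetric space of noncompact type, of dimension $D$ and rank $r$, and let $M=\Gamma\backslash X$ be a closed manifold. In this paper we bound two measures of the complexity of $\Gamma$ by the volume of $M$: the least number of generators $d(\Gamma)$, and the torsion in the homology of $\Gamma$.

The expected behavior of the torsion is described by a conjecture of Bergeron and Venkatesh \cite[Conjecture 1.3]{BV}. Fix a cocompact congruence lattice $\Gamma_0$ and an \emph{arithmetic module} $V$, that is, a $\Gamma_0$-stable lattice in a rational representation of the ambient group. Along a tower of congruence subgroups $\Gamma_m$ with trivial intersection, the ratio
\[
\frac{\log|H_i(\Gamma_m;V)_{\tors}|}{\vol(\Gamma_m\backslash X)}
\]
should tend to zero, with one exception. If $X$ has fundamental rank one and $i=(D-1)/2$, it should tend to an explicit positive constant. When $r\ge2$ the degree $i=1$ is never exceptional.

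Gelander \cite{Gelander} proved that $d(\Gamma)=O(\vol(M))$. In higher rank, sublinear bounds were first found for lattices with many commuting elements. Ab\'ert, Gelander and Nikolov \cite{AGN} treated right-angled lattices, and non-uniform lattices were treated in \cite{ABFG,LS}. For general lattices, Fr\k{a}czyk \cite{Fraczyk} bounded the first homology modulo $2$, and Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} proved that $d(\Gamma)$ is sublinear, using Poisson processes of low intensity. The strongest general estimate is due to Slutsky \cite{Slutsky}. If $M$ has large injectivity radius $R$, then
\begin{equation}\label{eq:slutsky}
\max\big\{d(\Gamma),\ \log|H_1(\Gamma;\Z)_{\tors}|\big\}\le C\vol(M)\,R^{-(r-1)/2}(\log R)^2 .
\end{equation}
This answers \cite[Question 6]{FMW} up to the logarithmic factor. Slutsky also proves the degree one case of the Bergeron--Venkatesh conjecture in higher rank for the trivial module $V=\Z$.

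With a nontrivial module, the entries of the relevant boundary matrices are exponential in $R$, and the torsion bound loses a factor $R$. The exponent in \eqref{eq:slutsky} can absorb this loss only when $r\ge4$. The goal of this paper is to prove a much faster rate of decay, which covers all modules and all $r\ge 2$.

\subsubsection*{Main Result}

From now on $r\ge2$. Let $\nu$ be the number of indivisible positive roots of $X$, which is the number of reflections in its Weyl group, and define
\[
\kappa:=2\nu+r-1 .
\]
Since $\nu\ge r$, we always have $\kappa\ge5$. We write $M_{<R}$ for the set of points of $M$ where the injectivity radius is less than $R$, and
\[
Q(M,R):=\vol(M)\Big(\frac{\log R}{R}\Big)^{\kappa}+\vol(M_{<R}).
\]

\begin{thm}\label{thm:main}
There is $R_0=R_0(X)$ such that the following hold for every $R\ge R_0$.
\begin{enumerate}
\item If $M=\Gamma\backslash X$ is a closed manifold with injectivity radius at least $\iota>0$, then
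\[
d(\Gamma)\le C\,Q(M,R),\qquad \log|H_1(\Gamma;\Z)_{\tors}|\le C\,Q(M,R)\log\log R,
\]
where $C$ depends only on $X$ and $\iota$.
\item Let $\Gamma_0$ act properly and cocompactly on $X$ by isometries, and let $V$ be a $\Gamma_0$-module which is free of finite rank over $\Z$. For every torsion-free subgroup $\Gamma$ of finite index in $\Gamma_0$, and $M=\Gamma\backslash X$,
\[
\log|H_i(\Gamma;V)_{\tors}|\le C'R\,Q(M,R),\qquad i\in\{0,1,D-2,D-1\},
\]
where $C'$ depends only on $X$, $\Gamma_0$ and $V$.
\end{enumerate}
\end{thm}

If $R$ is the injectivity radius of $M$, then $M_{<R}$ is empty, and the exponent $(r-1)/2$ in \eqref{eq:slutsky} is replaced by $\kappa$. For a split group $G$ we have $\kappa=\dim G-1$. For example, for $\SL_n(\R)$ the exponent rises from $(n-2)/2$ to $n^2-2$. In particular, \eqref{eq:slutsky} holds without the logarithmic factor.

A sequence $M_m$ \emph{Benjamini--Schramm converges} to $X$ if $\vol((M_m)_{<R})=o(\vol(M_m))$ for each fixed $R$. This holds for towers of normal subgroups with trivial intersection. It also holds for any sequence of distinct congruence subgroups of an irreducible cocompact arithmetic lattice \cite[Theorem 1.12]{ABB}.

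\begin{cor}\label{cor:BV}
Let $\Gamma_0$ and $V$ be as in Theorem \ref{thm:main}. Let $\Gamma_m$ be torsion-free subgroups of finite index such that $M_m=\Gamma_m\backslash X$ Benjamini--Schramm converges to $X$.
\begin{enumerate}
\item We have $\log|H_i(\Gamma_m;V)_{\tors}|=o(\vol(M_m))$ for $i\in\{0,1,D-2,D-1\}$. If $X=\HH^2\times\HH^2$, this holds for every $i$.
\item Suppose that $X$ is $\SL_3(\R)/\mathrm{SO}(3)$ or $\HH^2\times\HH^3$, that $\Gamma_0$ is arithmetic, that $V$ is a strongly acyclic arithmetic module, and that the injectivity radius of $M_m$ tends to infinity. Then $\log|H_2(\Gamma_m;V)|/\vol(M_m)$ converges to the positive constant predicted in \cite{BV}.
\end{enumerate}
\end{cor}

Here \emph{strongly acyclic} means that the Hodge Laplacians on $M_m$ with coefficients in $V\otimes\mathbb C$ have spectra bounded away from zero, in all degrees and uniformly in $m$. Such modules exist for both spaces \cite{BV}. In the situation of part 2 the corollary gives the conjectured limit in every degree. It makes no assumption on the congruence subgroup problem.

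\subsubsection*{Outline of the proof}

As in \cite{FMW,Slutsky}, we sample a Poisson process on $M$ and join nearby points. In \cite{Slutsky} the balls around the sample cover almost all of $M$, and the nerve lemma applies. Our sample is too sparse for that. We show instead that each edge needed for the nerve argument can be replaced by a detour through shorter edges.

We measure lengths in an invariant Finsler metric $\ell$, defined in Section \ref{sec:prelim}. Its balls of radius $L$ have volume of order $L^{r-1}e^{2L}$. The intensity $\lambda$ of the process is described by a constant $\Lambda\ge1$, through
\begin{equation}\label{eq:intensity}
\lambda=\Lambda/\Theta,\qquad \Theta:=L^{\nu+r-1}e^{L}.
\end{equation}
The balls of radius $L/2$ around the sample then cover a fraction $O(L^{-\nu})$ of the space. The number of pairs at distance at most $L$ is of order $L^{-\kappa}$ per unit volume. The main step is the following proposition.

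\begin{prop}\label{prop:main}
There is $C_0=C_0(X)$ with the following property. For all $A,B>0$ there is $\Lambda\ge 1$ such that the following holds for all sufficiently large $L$. Let $\cP$ be a Poisson process on $X$ with intensity \eqref{eq:intensity}, and let $a,b\in X$ satisfy $\ell(a,b)\le L+B\log L$. Then, with probability at least $1-L^{-A}$, there is a sequence $a=x_0,x_1,\dots,x_k=b$ with $k\le C_0\log L$, with $x_1,\dots,x_{k-1}\in\cP$, and with $\ell(x_{t-1},x_t)\le L$ for all $t$.
\end{prop}

A qualitative phenomenon of this kind was found for Voronoi percolation by Greb\'ik and Recke \cite{GR} (see also \cite{DGKRW}). They show that, at low intensity, any fixed fraction of the cells contains a unique unbounded cluster.

To prove Proposition \ref{prop:main} we count paths of a special shape. Together with the segment $ab$, each of them follows a large convex polygon in a flat. In Section \ref{sec:straight} we construct the sides of the polygon, and show that every step along a side gains a factor $L^{\nu}$ over the obvious count. In Section \ref{sec:lower} we join the sides and bound the expected number of paths from below. These paths have no short chords, which keeps their variance small (Section \ref{sec:second}). In Section \ref{sec:proof} we deduce Theorem \ref{thm:main}. That deduction follows the scheme of \cite{Slutsky}, which combines a fixed net, the Poisson sample and Gabber's lemma. Sections \ref{sec:prelim} and \ref{sec:ingredients} collect the tools.

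\section{Preliminaries}\label{sec:prelim}

\subsection{Torsion}

We use the following standard bound, known as Gabber's lemma.

\begin{lem}\label{lem:gabber}
If an integer matrix has $m$ rows, and all its columns have Euclidean norm at most $T\ge1$, then the torsion subgroup of its cokernel has order at most $T^m$.
\end{lem}

Indeed, this order divides every nonzero minor of maximal size, and Hadamard's inequality bounds such a minor.

\subsection{Symmetric spaces}

General references are \cite{GV,Helgason}. Write $X=G/K$, where $G$ is the identity component of the isometry group and $K$ fixes a point $o$. Let $\fa$ be a Cartan subspace, with closed Weyl chamber $\fa^+$, Weyl group $W$ and positive roots $\Sigma^+$. Let $m_\alpha=\dim\fg_\alpha$ and $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. We equip $\fa$ with the $W$-invariant norm
\begin{equation}\label{eq:norm}
\|v\|:=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha|\alpha(v)|,
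\end{equation}
which equals $\rho(v)$ on $\fa^+$. A vector is \emph{regular} if no root vanishes on it.

The \emph{vector distance} $\mu(x,y)$ is the unique $v\in\fa^+$ for which some element of $G$ maps $(x,y)$ to $(o,e^vo)$. It is Lipschitz in each variable. We define
\[
\ell(x,y):=\|\mu(x,y)\|,\qquad B_t(x):=\{y:\ell(x,y)\le t\},\qquad B_t:=B_t(o).
\]

Let $N$ and $\bar N$ be the unipotent groups of the positive and the negative roots. We define $\beta:X\to\fa$ and $h:G\to\fa$ by the Iwasawa decompositions
\[
x\in\bar Ne^{\beta(x)}o,\qquad g\in Ke^{h(g)}N.
\]
The group $\bar N\exp(\fa)$ acts simply transitively on $X$, and $\beta(gx)=\beta(go)+\beta(x)$ for $g$ in this group. In the coordinates $x=\bar ne^zo$ the volume is $e^{2\rho(z)}d\bar n\,dz$. Kostant's convexity theorem \cite{Kostant} states that
\begin{equation}\label{eq:kostant}
\beta(y)-\beta(x)\in\conv(W\mu(x,y)),\qquad h(g)\in\conv(W\mu(o,go)).
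\end{equation}
In particular
\begin{equation}\label{eq:lip}
\|\beta(y)-\beta(x)\|\le\ell(x,y),\qquad \|h(g)\|\le\ell(o,go).
\end{equation}
Thus $\ell(x,y)=\max_{g\in G}\|\beta(gy)-\beta(gx)\|$, and $\ell$ is a metric. It is bi-Lipschitz to the Riemannian distance, and every isometry of $X$ preserves it.

Finally, the Harish-Chandra function $\Xi(x):=\int_Ke^{-\rho(\beta(\sigma x))}d\sigma$ satisfies
\begin{equation}\label{eq:Xi}
e^{-\ell(o,x)}\le\Xi(x)\le C(1+\ell(o,x))^Ce^{-\ell(o,x)}
\end{equation}
(see \cite[Section 4.6]{GV}).

\subsection{The Poisson process}

Let $\cP$ be a Poisson process with intensity $\lambda$ times the volume, on $X$ or on $M$. We compute moments with the Mecke formula \cite[Theorem 4.4]{LP}. For measurable $f\ge0$,
\begin{equation}\label{eq:mecke}
\E\sum f(x_1,\dots,x_m;\cP)=\lambda^m\int\E f(x_1,\dots,x_m;\cP\cup\{x_1,\dots,x_m\})\,dx_1\cdots dx_m,
\end{equation}
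where the sum runs over ordered tuples of distinct points of $\cP$.

\section{Geometric Ingredients}\label{sec:ingredients}

This section lists the estimates on $X$ that we need. The constants $c,C>0$ depend only on $X$, and the proofs are in Appendix \ref{app}.

\begin{lem}\label{lem:volumes}
For $t\ge2$,
\[
ct^{r-1}e^{2t}\le\vol(B_t)\le Ct^{r-1}e^{2t},\qquad \int_{B_t}\Xi\le t^Ce^t,\qquad\int_{B_t}\Xi^2\le t^C.
\]
\end{lem}

For $m\ge2$, let $F_m(x_0,x_m)$ be the volume of the set of $(x_1,\dots,x_{m-1})\in X^{m-1}$ with $\ell(x_{t-1},x_t)\le L$ for $1\le t\le m$.

\begin{lem}\label{lem:chains}
For $L\ge2$ we have $F_m(x,y)\le L^{Cm}e^{mL-\ell(x,y)}$.
\end{lem}

The next lemma is the source of the exponent $\nu$.

\begin{lem}\label{lem:gain}
For all sufficiently large $T$,
\[
\int_{\{\bar n\in\bar N:\ \ell(o,\bar no)\le T\}}e^{-\rho(h(\bar n))}\,d\bar n\ge cT^{\nu}.
\]
\end{lem}

\begin{lem}\label{lem:contract}
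Suppose that $n\in N$ and $\bar n\in\bar N$ move $o$ by at most $T\ge1$ in the metric $\ell$. If $z\in\fa$ satisfies $\alpha(z)\ge s\ge CT$ for all $\alpha\in\Sigma^+$, then $e^{-z}ne^z$ and $e^z\bar ne^{-z}$ move $o$ by at most $e^{-s/2}$.
\end{lem}

The last lemma measures the set of isometries that almost fix a finite subset of a flat. For finite $\mathcal Q\subset\fa$, let $\wid_\alpha(\mathcal Q):=\max_{\mathcal Q}\alpha-\min_{\mathcal Q}\alpha$.

\begin{lem}\label{lem:stab}
There is a compact neighborhood $U$ of the identity in $G$ such that:
\begin{enumerate}
\item For every $v\in\fa$, the set of $g\in U$ that move both $o$ and $e^vo$ by at most $1$ has Haar measure at least $ce^{-2\|v\|}$.
\item For every finite $\mathcal Q\subset\fa$, the set of $g\in U^{-1}U$ that move every $e^qo$, $q\in\mathcal Q$, by at most $2$ has Haar measure at most
\[
C\exp\Big(-\sum_{\alpha\in\Sigma^+}m_\alpha\wid_\alpha(\mathcal Q)\Big).
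\]
\end{enumerate}
\end{lem}

\section{Straight Chains}\label{sec:straight}

In Sections \ref{sec:straight}--\ref{sec:second} we fix $B>0$, take $L$ large, and set
\[
j:=\lceil\log L\rceil,\qquad S:=B\log L+3.
\]
Constants may now depend on $B$, but never on $\Lambda$, $L$, $a$ or $b$. Factors such as $c^j$ and $e^{-S}$ are at least $L^{-C}$.

In this section we also fix a regular unit vector $\theta\in\fa^+$ and a number $\eps>0$, on which the constants may depend. Later both will be taken from a finite list that depends only on $X$.

\begin{defn}\label{def:straight}
A sequence $(x_0,\dots,x_j)$ in $X$ is a \emph{$\theta$-straight chain} if for all $1\le t\le j$:
\begin{enumerate}
\item[(S1)] $\ell(x_{t-1},x_t)\le L$, and $\ell(x_{t-1},x_t)\le L-S$ when $t\in\{1,j\}$;
\item[(S2)] $\|\mu(x_0,x_t)-\mu(x_0,x_{t-1})-L\theta\|\le\eps L$;
\item[(S3)] $\ell(x_0,x_t)+\ell(x_t,x_j)\le\ell(x_0,x_j)+\eps L$.
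\end{enumerate}
We denote by $\Phi(x_0,x_j)$ the volume of the set of $(x_1,\dots,x_{j-1})$ that complete $x_0,x_j$ to a $\theta$-straight chain.
\end{defn}

The definition is $G$-invariant, so $\Phi(x,y)$ depends only on $\mu(x,y)$. The main result of this section is the following.

\begin{prop}\label{prop:straight}
For large $L$ there is a vector $u=u(\theta)\in\fa^+$ with $\|u-jL\theta\|\le\eps jL$ such that
\[
\Phi(x,y)\ge L^{-C}\Theta^je^{-\|u\|}\qquad\text{whenever }\mu(x,y)=u.
\]
\end{prop}

\begin{proof}
Let $\delta=\frac12\min_{\alpha\in\Sigma^+}\alpha(\theta)$, and let $\eta>0$ be sufficiently small in terms of $\delta$ and $\eps$.

\noindent\textbf{Step 1:} We construct the individual steps. For $L'\in\{L,L-S\}$, let $E(L')$ be the set of elements $\bar ne^z$ such that, with $v:=z+h(\bar n)$,
\[
\ell(o,\bar no)\le\eta L,\qquad\|v-L\theta\|\le\eta L,\qquad\rho(v)\le L'-1.
\]
By \eqref{eq:lip} we have $\|z-L\theta\|\le2\eta L$. Hence $v\in\fa^+$, and $\alpha(z)\ge\delta L$ for all $\alpha\in\Sigma^+$. Write $\bar n=\sigma e^{h(\bar n)}n$ with $\sigma\in K$ and $n\in N$. Then $\ell(o,no)\le2\eta L$ and
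\[
\bar ne^z=\sigma e^v(e^{-z}ne^z).
\]
By Lemma \ref{lem:contract} the last factor moves $o$ by at most $1$. Therefore
\begin{equation}\label{eq:steplength}
\ell(o,go)\le\rho(v)+1\le L'\qquad\text{for all }g\in E(L').
\end{equation}
The vectors $v$ with $\|v-L\theta\|\le\eta L$ and $L'-2\le\rho(v)\le L'-1$ form a set of measure at least $cL^{r-1}$. Changing variables from $z$ to $v$ and using Lemma \ref{lem:gain}, we get
\begin{equation}\label{eq:stepweight}
\int_{E(L')o}e^{-\rho(\beta(x))}dx=\int e^{-\rho(h(\bar n))}d\bar n\int e^{\rho(v)}dv\ge cL^{\nu+r-1}e^{L'}.
\end{equation}

\noindent\textbf{Step 2:} We concatenate the steps. Take $g_t=\bar n_te^{z_t}$ in $E(L-S)$ for $t\in\{1,j\}$, and in $E(L)$ for $1<t<j$. Put $x_0=o$ and $x_t=g_1\cdots g_to$. We claim that this chain is $\theta$-straight.

Condition (S1) is \eqref{eq:steplength}. For $s<t$ we can write
\[
g_{s+1}\cdots g_t=\bar n\,e^{z_{s+1}+\dots+z_t},
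\]
where $\bar n$ is the product of the conjugates of $\bar n_i$ by $e^{z_{s+1}+\dots+z_{i-1}}$, for $s<i\le t$. The first factor moves $o$ by at most $\eta L$. By Lemma \ref{lem:contract}, each of the others moves $o$ by at most $e^{-\delta L/2}$. So $\ell(o,\bar no)\le2\eta L$. Since $\mu$ is Lipschitz and the sum of the $z_i$ lies in $\fa^+$,
\[
\|\mu(x_s,x_t)-(z_{s+1}+\dots+z_t)\|\le C_X\,\eta L ,
\]
with $C_X$ depending only on $X$. For small $\eta$ this implies (S2) and (S3).

The map $(g_1o,\dots,g_jo)\mapsto(x_1,\dots,x_j)$ preserves volume, and $\beta(x_j)=z_1+\dots+z_j$. Therefore \eqref{eq:stepweight} yields
\begin{equation}\label{eq:totalweight}
\int_X\Phi(o,y)e^{-\rho(\beta(y))}dy\ge(c\Theta)^je^{-2S}\ge L^{-C}\Theta^j.
\end{equation}

\noindent\textbf{Step 3:} We choose $u$. Since $\Phi(o,\cdot)$ is $K$-invariant, the left side of \eqref{eq:totalweight} equals $\int\Phi(o,y)\Xi(y)dy$. The integrand is supported in $B_{jL}$, and $\int_{B_{jL}}\Xi^2\le L^C$ by Lemma \ref{lem:volumes}. Hence some $y$ satisfies
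\[
\Phi(o,y)\ge L^{-C}\Theta^j\,\Xi(y)\ge L^{-C}\Theta^je^{-\ell(o,y)}.
\]
Let $u=\mu(o,y)$. A $\theta$-straight chain from $o$ to $y$ exists, so summing (S2) gives $\|u-jL\theta\|\le\eps jL$.
\end{proof}

We also need to locate a straight chain whose endpoints lie in the standard flat.

\begin{lem}\label{lem:heights}
Let $(x_0,\dots,x_j)$ be $\theta$-straight, with $x_0=e^qo$ and $x_j=e^{q+wu}o$, where $q\in\fa$, $w\in W$ and $u\in\fa^+$. Then
\[
\|\beta(x_t)-\beta(x_{t-1})-Lw\theta\|\le C_1\eps L\qquad(1\le t\le j),
\]
where $C_1$ depends only on $X$.
\end{lem}

\begin{proof}
By \eqref{eq:kostant}, the vectors
\[
\Delta_t=\mu(x_0,x_t)-w^{-1}(\beta(x_t)-\beta(x_0)),\qquad
\Delta'_t=\mu(x_t,x_j)-w^{-1}(\beta(x_j)-\beta(x_t))
\]
lie in the cone spanned by the positive coroots. On this cone $\rho\ge c\|\cdot\|$, with $c$ depending only on $X$. Since $\beta(x_j)-\beta(x_0)=wu$ and $\rho(u)=\ell(x_0,x_j)$, condition (S3) gives
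\[
\rho(\Delta_t)+\rho(\Delta'_t)=\ell(x_0,x_t)+\ell(x_t,x_j)-\ell(x_0,x_j)\le\eps L .
\]
So $\|\Delta_t\|\le\eps L/c$, and the claim follows from (S2).
\end{proof}

\section{Expected Number of Paths -- Lower Bound}\label{sec:lower}

Proposition \ref{prop:main} is trivial when $\ell(a,b)\le L$. We therefore assume that
\begin{equation}\label{eq:root}
L<\ell(a,b)\le L+B\log L .
\end{equation}

\begin{defn}\label{def:admissible}
Put $x_0=a$ and $x_k=b$. A tuple $(x_1,\dots,x_{k-1})$ of distinct points is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\ell(x_{t-1},x_t)\le L$ for $1\le t\le k$;
\item[(A2)] $\ell(x_s,x_t)\ge3L/2$ whenever $t-s\ge2$ and $(s,t)\ne(0,k)$.
\end{enumerate}
Let $\cA_k\subset X^{k-1}$ be the set of admissible tuples, and let $Z_k$ be the number of admissible tuples of points of $\cP$.
\end{defn}

\begin{prop}\label{prop:lower}
For large $L$, and for all $a,b$ satisfying \eqref{eq:root}, there is $k$ with $\log L\le k-1$ and $k\le C_0\log L$ such that
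\[
\E Z_k\ge L^{-C}\Lambda^{k-1}.
\]
Here $C_0$ depends only on $X$.
\end{prop}

We first choose the directions of the sides of the polygon. This is the only place where we use $r\ge2$.

\begin{lem}\label{lem:template}
There are $c_1>0$ and a finite list of tuples $(\theta_1,\dots,\theta_{p-1})$ of regular unit vectors in $\fa$, with $p\ge 3$, with the following property. For every unit vector $\theta_0$ there is a tuple in the list such that, setting $\theta_{i+p}=-\theta_i$ for $i\in\Z/2p\Z$:
\begin{enumerate}
\item[(a)] $\|\theta_{i+1}-\theta_i\|<1/10$ for all $i$;
\item[(b)] for each root $\alpha$, the cyclic sequence $\alpha(\theta_i)$ changes sign exactly twice, zeros being omitted;
\item[(c)] $\|\sum_{i=s}^{s+p-1}t_i\theta_i\|\ge c_1\sum_{i=s}^{s+p-1} t_i$ for all $s$ and all $t_i\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $\theta_0$, choose a $2$-plane in $\fa$ that contains $\theta_0$ and a regular vector. No root vanishes identically on this plane, so its unit circle has only finitely many points that are not regular. Choose regular points $\theta_1,\dots,\theta_{p-1}$, in order, on an open half circle from $\theta_0$ to $-\theta_0$, with gaps small enough for (a). Then (b) holds. Any $p$ consecutive vectors $\theta_i$ lie in an open half-plane, so (c) holds with some positive constant.

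Now perturb $\theta_0$ in the unit sphere of $\fa$, keeping $\theta_1,\dots,\theta_{p-1}$ fixed. Conditions (a) and (c) persist, with a smaller constant in (c). Condition (b) clearly persists for roots with $\alpha(\theta_0)\ne0$. If $\alpha(\theta_0)=0$, then $\alpha(\theta_{-1})$ and $\alpha(\theta_1)$ have opposite signs, so (b) holds whatever the new sign of $\alpha(\theta_0)$. Compactness of the unit sphere gives a finite list.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We may assume that $b=o$ and $a=e^{u_0}o$, with $u_0\in\fa^+$. Apply Lemma \ref{lem:template} to $\theta_0=u_0/\|u_0\|$. We take $\eps>0$ small, depending only on $C_1$, $c_1$ and the finite list.

For $1\le i\le p-1$, write $\theta_i=w_i\theta_i^+$ with $w_i\in W$ and $\theta_i^+\in\fa^+$. Define $u_i:=w_iu(\theta_i^+)$, using Proposition \ref{prop:straight}. Finally, set
\[
u_{i+p}:=-u_i,\qquad q_0:=0,\qquad q_{i+1}:=q_i+u_i\qquad(i\in\Z/2p\Z).
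\]
The points $q_i$ are the corners of a closed polygon in $\fa$. We call sides $0$ and $p$ \emph{short}, and the other $2(p-1)$ sides \emph{long}. A short side will consist of one step and a long side of $j$ steps. Side $0$ is the segment from $b$ to $a$. The other sides form a path from $a$ to $b$ with
\[
k:=2(p-1)j+1
\]
steps, which is in the required range.

\noindent\textbf{Step 1:} We count the positions of the corners. For small $\eps$, each $\alpha(u_i)$ has the same sign as $\alpha(\theta_i)$. By (b), $\alpha$ increases along one arc of the polygon and decreases along the other. So $\wid_\alpha(\{q_i\})=\frac12\sum_i|\alpha(u_i)|$, and by \eqref{eq:norm},
\begin{equation}\label{eq:perimeter}
\sum_{\alpha\in\Sigma^+}m_\alpha\wid_\alpha(\{q_i\})=\sum_{i=0}^{2p-1}\|u_i\|=2\|u_0\|+\sum_{i\ \mathrm{long}}\|u_i\|.
\end{equation}

Side $p$ is slightly too long to be a single step, so we move one corner. Put $q'_p:=q_p-(S-1)\theta_0$, and $q'_i:=q_i$ for $i\ne p$. By \eqref{eq:root} we have $\|q'_{p+1}-q'_p\|\le L-2$. This change alters \eqref{eq:perimeter} by $O(\log L)$.

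Let $G_0$ be the set of $g\in U$ that move both $a$ and $b$ by at most $1$. Let $\cY$ be the set of $(y_2,\dots,y_{2p-1})$ for which some $g\in G_0$ satisfies
\begin{equation}\label{eq:corners}
\ell(y_i,ge^{q'_i}o)<1,\qquad2\le i\le2p-1.
\end{equation}
We measure the set of pairs $(g,y)$ satisfying \eqref{eq:corners} in two ways. By part 1 of Lemma \ref{lem:stab}, its measure is at least $ce^{-2\|u_0\|}$. On the other hand, if $g$ and $g'$ satisfy \eqref{eq:corners} for the same $y$, then $g^{-1}g'\in U^{-1}U$ moves each of the $2p$ points $e^{q'_i}o$ by at most $2$. By part 2 of the lemma and \eqref{eq:perimeter}, the measure is therefore at most
\[
\vol(\cY)\cdot L^C\exp\Big(-2\|u_0\|-\sum_{i\ \mathrm{long}}\|u_i\|\Big).
\]
We conclude that
\begin{equation}\label{eq:volY}
\vol(\cY)\ge L^{-C}\exp\Big(\sum_{i\ \mathrm{long}}\|u_i\|\Big).
\end{equation}

\noindent\textbf{Step 2:} We fill in the long sides. Fix $y\in\cY$ and $g\in G_0$ as in \eqref{eq:corners}, and put $y_0=b$ and $y_1=a$. For each $1\le i\le p-1$ choose two $\theta_i^+$-straight chains:
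\[
\text{from }ge^{q_i}o\text{ to }ge^{q_{i+1}}o,\qquad\text{and from }ge^{q_{i+p+1}}o\text{ to }ge^{q_{i+p}}o.
\]
In both cases the endpoints are at vector distance $u(\theta_i^+)$. We traverse the second chain backwards. In all the chains we replace each endpoint $ge^{q_i}o$ by $y_i$, which moves it by at most $S$. By (S1), all the steps still have length at most $L$. Also $\ell(y_p,y_{p+1})\le L$. So we obtain a path from $a$ to $b$ that satisfies (A1).

By Proposition \ref{prop:straight}, the possible inner vertices of these chains form a set of volume at least
\begin{equation}\label{eq:fill}
L^{-C}\Theta^{2(p-1)j}\exp\Big(-\sum_{i\ \mathrm{long}}\|u_i\|\Big).
\end{equation}

\noindent\textbf{Step 3:} We verify (A2) for every path from Step 2. Close the path with the step from $b$ to $a$, and consider the function $\beta(g^{-1}\cdot)$ on its vertices. For large $L$, each step on side $i$ changes this function by $L\theta_i$, up to an error of norm at most $C_2\eps L$, where $C_2=C_1+1$. For long sides this is Lemma \ref{lem:heights}, together with \eqref{eq:lip} at the two replaced endpoints. For short sides it follows from \eqref{eq:root} and \eqref{eq:lip}.

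Let $x,x'$ be two vertices that are not adjacent in the closed polygon. The shorter arc between them has $m$ steps, with $2\le m\le(p-1)j+1$. Suppose that $t_i$ of these steps are on side $i$. By \eqref{eq:lip},
\begin{equation}\label{eq:chord}
\ell(x,x')\ge L\Big(\Big\|\sum_it_i\theta_i\Big\|-C_2\eps m\Big).
\end{equation}

If $m\le j$, the arc meets at most three consecutive sides. By (a) we get $\|\sum t_i\theta_i\|\ge9m/10$. For small $\eps$, \eqref{eq:chord} gives $\ell(x,x')\ge3mL/4\ge3L/2$.

Suppose that $m>j$. Any $p$ consecutive sides have exactly $(p-1)j+1$ steps, so the arc meets at most $p+1$ sides. If it meets at most $p$ sides, then $\|\sum t_i\theta_i\|\ge c_1j$ by (c). If it meets $p+1$ sides, then the first and last directions are opposite. After cancelling them against each other, we are left with a nonnegative combination of $p$ consecutive directions. Its coefficients sum to at least $j$, because the arc contains a whole long side. So again $\|\sum t_i\theta_i\|\ge c_1j$. As $m\le pj$, for small $\eps$ we get $\ell(x,x')\ge c_1jL/2$, which exceeds $3L/2$ for large $L$.

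This proves (A2). The inner vertices are distinct outside a null set, so \eqref{eq:volY}, \eqref{eq:fill} and Fubini's theorem give $\vol(\cA_k)\ge L^{-C}\Theta^{k-1}$. By \eqref{eq:mecke} and \eqref{eq:intensity},
\[
\E Z_k=\lambda^{k-1}\vol(\cA_k)\ge L^{-C}\Lambda^{k-1}.\qedhere
\]
\end{proof}

\section{Second Moment Calculations}\label{sec:second}

Condition (A2) makes it very unlikely that two different admissible paths share an inner vertex.

\begin{prop}\label{prop:second}
Fix $\Lambda$. For large $L$ and all $3\le k\le C_0\log L$ we have $\Var(Z_k)\le2\,\E Z_k$.
\end{prop}

\begin{proof}
By \eqref{eq:mecke},
\[
\E Z_k^2=\lambda^{k-1}\int_{\cA_k}\E Z_k(\cP\cup\{x_1,\dots,x_{k-1}\})\,dx .
\]
It is therefore enough to fix $x\in\cA_k$ and to show that the expectation inside the integral is at most $\E Z_k+2$.

Let $x'$ be an admissible tuple of points of $\cP\cup\{x_1,\dots,x_{k-1}\}$. Its \emph{pattern} records, for each position $1\le t\le k-1$, whether $x'_t$ is \emph{new} (a point of $\cP$), and otherwise which $x_s$ it equals. There are at most $k^k$ patterns, and we split them into three classes.

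If all the positions are new, the expected number of tuples is $\E Z_k$.

If no position is new, then $x'=x$. Indeed, by (A2) the only $x_s$ with $1\le s\le k-1$ within distance $L$ of $a$ is $x_1$. The only other vertices of the path within distance $L$ of an inner vertex $x_t$ are $x_{t-1}$ and $x_{t+1}$. As the entries of $x'$ are distinct, $x'_t=x_t$ by induction on $t$. This class contributes $1$.

In any other pattern, the new positions form a nonempty family of maximal intervals $s<t<s+m$, with $2\le m<k$. The points $x'_s$ and $x'_{s+m}$ are determined by the pattern. Since $m<k$, condition (A2) for $x'$ requires $\ell(x'_s,x'_{s+m})\ge3L/2$. By \eqref{eq:mecke}, the expected number of tuples with this pattern is at most the product, over the intervals, of $\lambda^{m-1}F_m(x'_s,x'_{s+m})$. For large $L$ we have $\lambda\le e^{-L}$, so Lemma \ref{lem:chains} bounds each factor by
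\[
e^{-(m-1)L}L^{Cm}e^{mL-3L/2}\le L^{Ck}e^{-L/2}\le e^{-L/3}.
\]
Here we used $k=O(\log L)$. Altogether these patterns contribute at most $k^ke^{-L/3}\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $k$ from Proposition \ref{prop:lower}. Since $k-1\ge\log L$, we have $\E Z_k\ge L^{\log\Lambda-C}$, where $C$ does not depend on $\Lambda$. Choose $\Lambda$ with $\log\Lambda\ge A+C+1$. By Chebyshev's inequality and Proposition \ref{prop:second}, for large $L$,
\[
\PP(Z_k=0)\le\frac{\Var(Z_k)}{(\E Z_k)^2}\le\frac2{\E Z_k}\le L^{-A}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We now transfer Proposition \ref{prop:main} to a closed manifold $M=\Gamma\backslash X$ with injectivity radius at least $\iota$. In part 2 of the theorem, $\iota$ can be chosen to depend only on $\Gamma_0$, because the elements of infinite order in $\Gamma_0$ have displacement bounded below.

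\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $B=2\nu+3$ and $A=\kappa+2\nu+7$, and take $\Lambda$ from Proposition \ref{prop:main}. Put
\[
L=c_2R/\log R,\qquad T=L/2+(\nu+1)\log L .
\]
Here $c_2=c_2(X)$ is so small that, for large $R$, every $\ell$-ball of radius $T+C_0L\log L$ lies in the concentric Riemannian ball of radius $R/2$. By Lemma \ref{lem:volumes}, for large $R$,
\begin{equation}\label{eq:cover}
L\le\lambda\vol(B_T)\le L^{\nu+3}.
\end{equation}

\noindent\textbf{Step 1:} We fix a model for $M$. Let $\delta=\min(\iota,1)$. Choose a maximal $\delta$-separated subset of $M$ for the Riemannian distance, and lift it to $X$. Let $\cK$ be the $2$-skeleton of the nerve of the open Riemannian $\delta$-balls around the lifted points. These balls are convex and cover $X$, so $\cK$ is connected and simply connected by the nerve lemma. The group $\Gamma$ acts freely on $\cK$. The vertex degrees are bounded in terms of $X$ and $\iota$, and there are at most $C\vol(M)$ orbits of edges.

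Call a vertex \emph{thick} if the injectivity radius at its image in $M$ is at least $R-1$. By volume comparison, at most $C\vol(M_{<R})$ orbits of edges have an endpoint that is not thick.

\noindent\textbf{Step 2:} We construct a graph with few edges. Take a Poisson process on $M$ with intensity \eqref{eq:intensity}, and let $\cP\subset X$ be its preimage. Join two points of $\cP$ by a \emph{random edge} if they lie in different $\Gamma$-orbits and their $\ell$-distance is at most $L$. By \eqref{eq:mecke} and Lemma \ref{lem:volumes}, the expected number of orbits of random edges is at most
\begin{equation}\label{eq:edges}
\lambda^2\vol(M)\vol(B_L)\le C\Lambda^2L^{-2\nu-r+1}\vol(M)=C\Lambda^2L^{-\kappa}\vol(M).
\end{equation}

For a thick vertex $y$ with $B_T(y)\cap\cP\ne\emptyset$, let $f(y)$ be the point of $\cP$ nearest to $y$ in the metric $\ell$. It is almost surely unique. For any other vertex put $f(y)=y$. Call an edge $yy'$ of $\cK$ \emph{good} if $f(y)$ and $f(y')$ lie in $\cP$ and are joined by a path of at most $C_0\log L$ random edges. The empty path is allowed.

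Suppose that $y$ and $y'$ are thick. The open Riemannian ball of radius $R-1$ around $y$ embeds in $M$. Inside it, $\cP$ is a Poisson process whose points lie in different orbits. If $a\in B_T(y)$ and $b\in B_T(y')$, then $\ell(a,b)\le2T+C\le L+B\log L$. Every path from $a$ to $b$ of the kind given by Proposition \ref{prop:main} stays in the embedded ball. If $yy'$ is not good, then either one of $B_T(y)$, $B_T(y')$ misses $\cP$, or two distinct points $a,b\in\cP$ in these balls are not joined by such a path. By \eqref{eq:mecke}, \eqref{eq:cover} and Proposition \ref{prop:main},
\begin{equation}\label{eq:bad}
\PP(yy'\text{ is not good})\le2e^{-L}+L^{2\nu+6}L^{-A}\le L^{-\kappa}.
\end{equation}

For each edge $yy'$ that is not good, add an \emph{extra edge} from $f(y)$ to $f(y')$. By Step 1, \eqref{eq:edges} and \eqref{eq:bad}, the expected number of orbits of random and extra edges is at most $C\,Q(M,R)$. We fix a sample for which this number is at most $C\,Q(M,R)$.

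Map each vertex $y$ of $\cK$ to $f(y)$. Map each good edge to a path as above, and each other edge to its extra edge. Since $\Gamma$ acts freely on $\cK$, we can make these choices equivariantly. Let $Y$ be the image of the $1$-skeleton of $\cK$. It is a connected graph with a free $\Gamma$-action. The number $E$ of edges of $\Gamma\backslash Y$ satisfies $1\le E\le C\,Q(M,R)$. As $\Gamma$ is a quotient of $\pi_1(\Gamma\backslash Y)$, we obtain
\[
d(\Gamma)\le E\le C\,Q(M,R).
\]

\noindent\textbf{Step 3:} We bound the torsion. For each triangle of $\cK$, attach a $2$-cell to $Y$ along the image of its boundary. This gives a free $\Gamma$-complex $Y'$ and an equivariant map $\cK\to Y'$. Since $X$ is contractible, there is also an equivariant map $Y'\to X$. Since $\cK$ is simply connected, the composite induces an isomorphism
\[
H_1(\Gamma\backslash\cK;V)\to H_1(M;V)=H_1(\Gamma;V).
\]
So $H_1(\Gamma;V)$ is a direct summand of $H_1(\Gamma\backslash Y';V)$. The torsion of the latter group embeds in the cokernel of the boundary map $\partial_2$ of the complex
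\[
C_*:=(C_*(Y')\otimes V)_\Gamma .
\]
Also, $H_0(\Gamma;V)$ is the cokernel of $\partial_1$, because $Y'$ is connected.

If $V=\Z$, the matrix of $\partial_2$ has $E$ rows, and its columns have norm at most $3C_0\log L$. Lemma \ref{lem:gabber} gives $\log|H_1(\Gamma;\Z)_{\tors}|\le CE\log\log R$. This completes part 1.

For part 2, fix a basis $(e_s)$ of $V$. The vertices of $Y'$ are points of $X$, and the vertices of any one cell form a set of diameter $O(R)$. Since $\Gamma_0$ is cocompact, we can choose for each cell $\tau$ an element $\gamma_\tau\in\Gamma_0$ such that $\gamma_\tau o$ is within a bounded distance of a vertex of $\tau$. We can do this so that $\gamma_{\gamma\tau}=\gamma\gamma_\tau$ for $\gamma\in\Gamma$.

The elements $\tau\otimes\gamma_\tau e_s$, with $\tau$ running over orbit representatives, form a basis of $C_*$. In this basis, each occurrence of a cell $\tau'$ in the boundary of $\tau$ contributes a block, which is $\pm$ the matrix of $\gamma_{\tau'}^{-1}\gamma_\tau$ on $V$. By the \v{S}varc--Milnor lemma, this element has word length $O(R)$ in $\Gamma_0$. So all the columns of $\partial_1$ and $\partial_2$ have norm at most $e^{C'R}$. Both matrices have at most $(E+1)\operatorname{rank}V$ rows. Lemma \ref{lem:gabber} now proves part 2 for $i=0,1$.

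Finally, let $\omega$ be the orientation character of $\Gamma_0$, and let $V'=\mathrm{Hom}(V\otimes\omega,\Z)$. By Poincar\'e duality and the universal coefficient theorem,
\[
H_i(M;V)_{\tors}\cong H^{D-i}(M;V\otimes\omega)_{\tors}\cong H_{D-1-i}(M;V')_{\tors}.
\]
So the cases $i=D-1$ and $i=D-2$ follow from the cases $i=0$ and $i=1$ for $V'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BV}]
Fix $R\ge R_0$ and $i\in\{0,1,D-2,D-1\}$. By Theorem \ref{thm:main},
\[
\limsup_{m\to\infty}\frac{\log|H_i(\Gamma_m;V)_{\tors}|}{\vol(M_m)}\le C'R\Big(\frac{\log R}{R}\Big)^{\kappa}.
\]
Since $\kappa>1$, the right side tends to zero as $R\to\infty$. The group $H_D$ is torsion-free, so for $D=4$ all the degrees are covered. This proves part 1.

Both spaces in part 2 have dimension $5$ and fundamental rank one. Under the hypotheses of part 2, all the groups $H_i(\Gamma_m;V)$ are finite, and Bergeron and Venkatesh \cite[Section 1.4 and Theorem 4.5]{BV} prove that
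\[
\frac1{\vol(M_m)}\sum_i(-1)^{i+(D-1)/2}\log|H_i(\Gamma_m;V)|
\]
converges to the positive constant in their conjecture. By part 1, every term with $i\ne2$ tends to zero.
\end{proof}

\section{Discussion}

The exponent $\kappa$ has two sources. The summand $r-1$ comes from the volume of Finsler balls. The summand $2\nu$ comes from Lemma \ref{lem:gain}, which lets us work with an intensity $L^{\nu}$ times smaller than the one needed to cover a fixed fraction of the space. The number of edges is quadratic in the intensity.

The gain in Lemma \ref{lem:gain} is also present in rank one, but there a flat contains no polygon as in Lemma \ref{lem:template}. The conclusion itself fails for hyperbolic surfaces, where $d(\Gamma)$ is proportional to the area.

We do not claim that $\kappa$ is optimal for $d(\Gamma)$. For non-uniform lattices of higher rank the true size is at most logarithmic in the volume \cite{LS}, and our method does not give even a power saving. We have also treated only closed manifolds with a lower bound on the injectivity radius, whereas the qualitative results of \cite{Slutsky} for trivial coefficients allow cusps and short geodesics. Finally, our argument says nothing about the individual degrees $2\le i\le D-3$, apart from the five-dimensional case in Corollary \ref{cor:BV}.

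\appendix

\section{Proofs for Section \ref{sec:ingredients}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:volumes}]
The image of the volume under $\mu(o,\cdot)$ has density proportional to $\prod_{\alpha\in\Sigma^+}\sinh^{m_\alpha}\alpha(v)$ on $\fa^+$. This density is at most $Ce^{2\rho(v)}$. It is at least $ce^{2\rho(v)}$ at any fixed positive distance from the walls. We integrate over $\{v\in\fa^+:\rho(v)\le t\}$ and use \eqref{eq:Xi}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:chains}]
Assume that $x=o$. Define $F_m^+$ like $F_m$, but allow the last step to have length $L+1$. Let $\Omega$ be the set of points within $\ell$-distance $1$ of $Ky$. Then $F_m^+(o,\cdot)\ge F_m(o,y)$ on $\Omega$. The density in the previous proof gives $\vol(\Omega)\ge ce^{2\ell(o,y)}$. By \eqref{eq:lip}, we have $e^{-\rho\circ\beta}\ge e^{-\ell(o,y)-1}$ on $\Omega$. Therefore
\[
ce^{\ell(o,y)}F_m(o,y)\le\int_XF_m^+(o,y')e^{-\rho(\beta(y'))}dy' .
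\]
For every $x'\in X$ and $t>0$,
\[
\int_{B_t(x')}e^{-\rho\circ\beta}=e^{-\rho(\beta(x'))}\int_{B_t}\Xi .
\]
Applying this $m$ times bounds the right side above by $(\int_{B_{L+1}}\Xi)^m$. By Lemma \ref{lem:volumes}, this is at most $L^{Cm}e^{mL}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gain}]
Write $\psi(\bar n)=\rho(h(\bar n))$. We first recall the classical inequalities
\begin{equation}\label{eq:psi}
\psi\ge0,\qquad\ell(o,\bar no)\le C(1+\psi(\bar n)).
\end{equation}
Let $\xi$ be a unit vector spanning the top exterior power of the Lie algebra of $N$, inside the exterior algebra of $\fg$. Then $|\Ad(\bar n)\xi|=e^{2\psi(\bar n)}$. The vector $\Ad(\bar n)\xi-\xi$ is a sum of vectors of lower weight, so it is orthogonal to $\xi$. This gives $\psi\ge0$.

The stabilizer of $\xi$ in $\bar N$ is trivial, and orbits of unipotent groups are closed. Hence $Y\mapsto|\Ad(\exp Y)\xi|^2$ is a proper polynomial on the Lie algebra of $\bar N$. By the \L ojasiewicz inequality it is at least $c|Y|^{c}$. Since $\ell(o,\exp(Y)o)\le C\log(2+|Y|)$, we obtain \eqref{eq:psi}.

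The Gindikin--Karpelevich formula \cite[Chapter IV, Theorem 6.14]{Helgason} expresses
\[
I(s):=\int_{\bar N}e^{-(1+s)\psi}d\bar n,\qquad s>0,
\]
as a product over the $\nu$ indivisible positive roots. Each factor is positive for $s>0$ and has a simple pole at $s=0$. Hence $cs^{-\nu}\le I(s)\le Cs^{-\nu}$ for $0<s\le1$. Now
\[
\int_{\{\psi\le T\}}e^{-\psi}d\bar n\ge I(s)-e^{-sT/2}I(s/2).
\]
Taking $s=C_3/T$, with $C_3$ a large constant, bounds this below by $cT^\nu$. By \eqref{eq:psi}, the same bound holds for the set in the lemma, with a different $c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
We have $\|\Ad(n)\|\le e^{CT}$. The operator $\operatorname{ad}(\log n)$ is a fixed polynomial in the unipotent operator $\Ad(n)$, so $|\log n|\le e^{CT}$. Conjugation by $e^{-z}$ multiplies the $\alpha$-component of $\log n$ by $e^{-\alpha(z)}\le e^{-s}$. Finally, $\exp(Y)$ moves $o$ by at most $C|Y|$. This proves the claim for $n$, and the proof for $\bar n$ is the same.
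\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
Write $Y\in\fg$ as $Y_0+\sum_\alpha Y_\alpha$, where the sum runs over all roots and $Y_0$ centralizes $\fa$. Fix a regular $z\in\fa$. The map
\[
\pi(g):=\big((\Ad(g)z)_\alpha\big)_\alpha\in\bigoplus_\alpha\fg_\alpha
\]
is a submersion at the identity. Choose $U$ so small that $U^{-1}U$ is relatively compact in a chart in which $\pi$ is a coordinate projection.

For part 1, let $\eta>0$ be a small constant. Consider $g=\exp Y$ with $|Y_0|\le\eta$ and $|Y_\alpha|\le\eta\min(1,e^{\alpha(v)})$ for all roots $\alpha$. Then both $g$ and $e^{-v}ge^v$ are close to the identity, so $g$ lies in $U$ and moves $o$ and $e^vo$ by at most $1$. These elements have measure at least
\[
c\prod_{\alpha\in\Sigma^+}e^{-m_\alpha|\alpha(v)|}=ce^{-2\|v\|}.
\]

For part 2, suppose that $g$ moves $e^qo$ by at most $2$. Then $e^{-q}ge^q$ lies in a fixed compact set, so
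\[
\Ad(e^{-q}ge^q)z=\Ad(e^{-q})\Ad(g)z
\]
is bounded. Hence $|(\Ad(g)z)_\alpha|\le Ce^{\alpha(q)}$ for every root $\alpha$. If this holds for all $q\in\mathcal Q$, then $\pi(g)$ lies in a product of balls whose total volume is at most
\[
C\prod_{\alpha}\exp\Big(m_\alpha\min_{\mathcal Q}\alpha\Big)=C\exp\Big(-\sum_{\alpha\in\Sigma^+}m_\alpha\wid_\alpha(\mathcal Q)\Big).
\]
The claim follows from the choice of $U$.
\end{proof}

\end{document}
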